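# Optimal gradient regularity for the infinity-Poisson equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the optimal Hölder regularity of viscosity solutions of $\Delta_\infty u=f$ in the plane. If $f$ is Hölder continuous, solutions satisfy a $C^{1,1/3}$ estimate. If $f$ is only bounded, the estimate holds up to a logarithm, and a logarithmic loss occurs even for continuous $f$. In every dimension, bounded $f$ gives a Hölder continuous gradient. We also prove the sharp gradient estimate for planar $p$-harmonic functions with a constant independent of $p\ge2$. The planar results rest on a degree argument that compares a solution with Aronsson's examples.

## 1. Introduction

Let $\Delta_\infty u=\langle D^2u\,Du,Du\rangle$. Equations and inequalities for $\Delta_\infty$ are understood in the viscosity sense, and $[\,\cdot\,]_{\alpha,E}$ denotes the $\alpha$-Hölder seminorm on $E$.

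Araújo, Teixeira and Urbano [ATU2] proved Lipschitz regularity for a two-phase free boundary problem in which each phase satisfies
$$\Delta_\infty u=f,\qquad f\text{ bounded}.\tag{1.1}$$
The optimal regularity for (1.1) itself has remained open. Scaling, and Aronsson's infinity-harmonic function $|x_1|^{4/3}-|x_2|^{4/3}$ [A1], suggest $C^{1,1/3}$. This is correct for radial singularities [ART] and at the free boundary of the obstacle problem [RTU]. The analogous prediction for the $p$-Laplacian, the $C^{p'}$ conjecture, is true in the plane [ATU1].

### Previous results

*The case $f=0$.* In the plane, Savin [S] proved $C^1$ regularity, and Evans and Savin [ESa] proved $C^{1,\alpha}$ estimates for a small $\alpha$. Xu [X] recently proved that every planar solution lies in $C^{1,1/3}_{\rm loc}$. He asked whether there is a universal $C^{1,1/3}$ estimate, and whether planar $p$-harmonic functions are uniformly $C^{1,1/3}$ for $p\ge2$ [X, Remark 1.5(i),(iii)]. Sobral, Teixeira and Urbano [STU] deduced from his work universal estimates for every exponent below $1/3$.

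For $n\ge3$, Evans and Smart [ESm] proved everywhere differentiability. A recent preprint of OpenAI [O, Theorem 1.1] proves that, for some $\alpha_n\in(0,1/3]$,
$$\Delta_\infty h=0\text{ in }B_1\subset\mathbb R^n\quad\Longrightarrow\quad[Dh]_{\alpha_n,B_{1/2}}\le C_n\operatorname{osc}_{B_1}h.\tag{1.2}$$

*Variable $f$.* Lindgren [L] proved linearity of blow-ups for continuous $f$, and everywhere differentiability for $f\in C^1$. Koch, Zhang and Zhou [KZZ] obtained planar Sobolev estimates for powers of $|Du|$. To my knowledge, continuity of $Du$ was not known for general smooth $f$ in any dimension $n\ge2$, nor was differentiability for bounded $f$.

### New results

The statements are normalized. The general case follows from $\Delta_\infty(tu)=t^3\Delta_\infty u$.

**Theorem 1.** *Let $u\in C(B_1)$, $B_1\subset\mathbb R^2$, satisfy $|u|\le1$ and $|\Delta_\infty u|\le1$. Then $u\in C^1(B_1)$, and the following hold.*

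*(a) There are absolute constants $C,N$ such that*
$$|Du(x)-Du(y)|\le C|x-y|^{1/3}\Big(\log\frac2{|x-y|}\Big)^N\qquad(x\ne y\in B_{1/2}).$$

*(b) If $\Delta_\infty u=f$ with $|f|\le1$ and $[f]_{\theta,B_1}\le1$ for some $\theta\in(0,1]$, then $[Du]_{1/3,B_{1/2}}\le C(\theta)$.*

Aronsson's example shows that the exponent $1/3$ is optimal. Part (b) is new even for $f=0$, where it answers Xu's first question. For bounded $f$, the predicted endpoint regularity is false.

**Theorem 2.** *Let $n\ge2$ and $0<b\le1/3$. The function*
$$u(x)=\big(|x_1|^{4/3}-|x_2|^{4/3}\big)\Big(\log\frac4{|(x_1,x_2)|}\Big)^b$$
*solves $\Delta_\infty u=f$ in $B_1\subset\mathbb R^n$ with $f$ bounded, and with $f$ continuous if $b<1/3$. It is not $C^{1,1/3}$ near $0$.*

Thus, in the plane, (1.1) implies $C^{1,\alpha}$ regularity exactly when $\alpha<1/3$.

**Theorem 3.** *Let $n\ge3$, and let $u\in C(B_1)$ satisfy $|u|\le1$ and $|\Delta_\infty u|\le1$. Then $\|u\|_{C^{1,\beta_n}(B_{1/2})}\le C(n)$, where $\beta_n=\alpha_n/(11+10\alpha_n)$.*

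The last result answers Xu's second question. Let
$$\alpha(p)=\frac16\Big(\frac p{p-1}+\sqrt{1+\frac{14}{p-1}+\frac1{(p-1)^2}}\Big)>\frac13$$
be the sharp exponent of Iwaniec and Manfredi [IM]. For quantitative work at fixed $p$, see [STU, MSTU].

**Theorem 4.** *There is an absolute constant $C$ such that, for all $2\le p<\infty$, every $p$-harmonic function in $B_1\subset\mathbb R^2$ satisfies*
$$[Du]_{\alpha(p),B_{1/2}}\le C\|Du\|_{L^\infty(B_{3/4})}.$$

Theorems 1 and 3 apply in each phase of the problem in [ATU2]. When the equation holds across the interface, as for $\Delta_\infty u=\chi_{\{u>0\}}-\chi_{\{u<0\}}$, they also show that the free boundary is a $C^{1,\alpha}$ hypersurface away from $\{Du=0\}$. In the plane this holds for every $\alpha<1/3$.

Theorem 3 is a perturbative consequence of (1.2). The other theorems use neither [O] nor [X]. We do not determine the best power $N\ge1/3$ in Theorem 1(a), or the optimal exponent for $n\ge3$.

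### Method

Rotations, translations and multiples of Aronsson's function form a four-parameter family. One member matches the gradient of a given solution at two prescribed points. If that member were much steeper than the solution, their difference would have two saddle points but total index $-1$, which is impossible. This is in the spirit of Finn and Osserman's comparison of minimal graphs with Scherk's surface [FO].

For variable $f$ the argument becomes an almost-monotonicity statement. We iterate it using the anisotropic scaling of Evans and Savin [ESa].

## 2. Tools, and the proof of Theorem 3

We use five standard facts.

**(T1) Strict comparison** [CIL, LW]. Let $\Omega$ be bounded and $u,v\in C(\overline\Omega)$. If $\Delta_\infty u\ge a>b\ge\Delta_\infty v$ for constants $a,b$, then $u-v$ attains its maximum on $\partial\Omega$.

**(T2) Lipschitz bound** [L]. If $|u|\le1$ and $|\Delta_\infty u|\le1$ in $B_1$, then $u$ is $C_1$-Lipschitz in $B_{3/4}$, with $C_1$ absolute. This follows from (T1) with the barriers $u(x_0)\pm C_1(|x-x_0|-|x-x_0|^2)$.

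**(T3) Jensen's auxiliary functions** [J, Lq]. Let $\Omega$ be a bounded domain, $g$ Lipschitz, and $\sigma>0$. There are $h^\pm\in C(\overline\Omega)$, equal to $g$ on $\partial\Omega$, such that
$$0\le h^+-h^-\le C\sigma\operatorname{diam}\Omega,$$
and both $h^+$ and $-h^-$ are supersolutions of $\min\{|Dh|-\sigma,-\Delta_\infty h\}=0$.

**(T4) Regularization.** Let $\Omega\subset\mathbb R^2$ be an ellipse and $c\in\mathbb R$. Let $g^\varepsilon$ be smooth, uniformly Lipschitz, and uniformly convergent to $g$. For $0<\varepsilon\le1$ the equation
$$\Delta_\infty h+\varepsilon\Delta h=c\tag{2.1}$$
has a solution $h^\varepsilon\in C^2(\overline\Omega)$ with boundary values $g^\varepsilon$, and $h^\varepsilon$ is real analytic in $\Omega$. Along a sequence $\varepsilon\to0$, these converge uniformly to a solution of $\Delta_\infty h=c$ with boundary values $g$.

Here is the justification. Adding to $g^\varepsilon$ large multiples of a quadratic defining function of $\Omega$ gives barriers, and the first derivatives obey the maximum principle. Hence [GT, Theorem 13.8] gives existence. The boundary barriers $g^\varepsilon(x_0)\pm C|x-x_0|^{1/2}$, together with comparison with translates, give a $C^{0,1/2}(\overline\Omega)$ bound independent of $\varepsilon$.

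**(T5) Critical points of differences.** Let $h,w$ be analytic solutions of the same planar equation $a_{ij}(Dz)z_{ij}=c$. Suppose $Dh(x_0)=Dw(x_0)$, the matrix $(a_{ij})$ is smooth and positive definite near this vector, and $h-w$ is not constant near $x_0$. Then $x_0$ is an isolated zero of $Dh-Dw$ of index at most $-1$. Moreover, $h-w-(h-w)(x_0)$ has at least four sectors of alternating sign at $x_0$.

Indeed, $h-w$ solves a linear elliptic equation with no zeroth-order term. Its first nonconstant Taylor term has degree $l\ge2$ and is harmonic after a linear change of variables. The index is $1-l$, and there are $2l$ sectors.

We also use the identity
$$\Delta_\infty\phi(u)=\phi'(u)^3\Delta_\infty u+\phi'(u)^2\phi''(u)|Du|^4.\tag{2.2}$$
When $\phi'>0$, it applies to viscosity inequalities through test functions.

**Lemma 2.1.** *Let $\Omega\subset\mathbb R^n$ be an ellipsoid of diameter at most $L$, and let $u$ be $L$-Lipschitz on $\overline\Omega$. Let $h\in C(\overline\Omega)$ equal $u$ on $\partial\Omega$. If $|c|\le1$, $0<\delta\le1$, $|\Delta_\infty u-c|\le\delta$ and $\Delta_\infty h=c$, then $|u-h|\le C(L)\delta^{1/10}$.*

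*Proof.* Subtract a constant so that $|u|\le C$. Comparison with $\pm(C-2|x-x_0|^{4/3})$, for a nearby point $x_0\notin\overline\Omega$, gives $|h|\le C$. So we may assume that $\delta$ is small.

Suppose $|c|>\sqrt\delta$. Then one of the numbers $(1\pm2\sqrt\delta)^3c$ exceeds $c+\delta$, and the other is less than $c-\delta$. Comparing $u$ with $(1\pm2\sqrt\delta)h$ gives $|u-h|\le C\sqrt\delta$.

Suppose $|c|\le\sqrt\delta$, and put $\sigma=\delta^{1/10}$. Both $z=u$ and $z=h$ satisfy $|\Delta_\infty z|\le2\sigma^5$. Take $h^\pm$ from (T3) with $g=u$. They are bounded by $C$, since $h^+\ge\min g$ and $h^-\le\max g$. By (2.2),
$$\Delta_\infty\big(h^+-10\sigma(h^+)^2\big)\le-5\sigma^5.$$
Thus (T1) gives $z\le h^++C\sigma$. Similarly $z\ge h^--C\sigma$. Hence $|u-h|\le C\sigma$. ∎

Write $v_{y,r}(z)=(v(y+rz)-v(y))/r$.

**Lemma 2.2.** *Let $v$ be Lipschitz, $B$ a ball, and $r_0\le1$. Suppose that, for all $y\in B$ and $r\le r_0$, there is a function $h$ with*
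$$|v_{y,r}-h|\le Ar^{1/10}\text{ in }B_1,\qquad[Dh]_{\alpha,B_1}\le A.$$
*Then $v\in C^{1,\beta}_{\rm loc}(B)$ with $\beta=\alpha/(11+10\alpha)$. The interior bounds for $Dv$ depend only on $A,\alpha,r_0,B$ and the Lipschitz constant.*

*Proof.* For $t\le r$, the function $v$ is within $A(r^{11/10}+r^{-\alpha}t^{1+\alpha})$ of an affine function on $B_t(y)$. For $t=r^{1+1/(10+10\alpha)}$, this error equals $2At^{1+\beta}$. Campanato's characterization of $C^{1,\beta}$ completes the proof. ∎

*Proof of Theorem 3.* Let $y\in B_{5/8}$ and $r\le1/20$. By (T2), $u_{y,r}$ is $C_1$-Lipschitz on $\overline B_2$, and $|\Delta_\infty u_{y,r}|\le r$. Let $h$ be the infinity-harmonic function in $B_2$ with the same boundary values. Lemma 2.1 gives $|u_{y,r}-h|\le Cr^{1/10}$, and (1.2) gives $[Dh]_{\alpha_n,B_1}\le C(n)$. Apply Lemma 2.2. ∎

## 3. The coincidence lemma

From now on $n=2$. Fix $c\in\mathbb R$ and $\varepsilon\ge0$. For $\zeta=|\zeta|(\cos2\varphi,\sin2\varphi)$, put $e=(\cos\varphi,\sin\varphi)$ and
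$$k=\frac{-3c}{1+\sqrt{1+9c^2|\zeta|^2}},\qquad a_\pm=k|\zeta|^2\pm|\zeta|,\qquad\Psi(t)=\frac{t^4}4+\frac{3\varepsilon t^2}2.$$
For $\zeta\ne0$ we have $a_+>0>a_-$ and $1/a_++1/a_-=3c$. Define
$$W_\zeta(\xi)=a_+\Psi(\xi\cdot e)+a_-\Psi(\xi\cdot e^\perp).$$
With $q_\zeta(\xi)=\zeta_1(\xi_1^2-\xi_2^2)+2\zeta_2\xi_1\xi_2$, this reads
$$W_\zeta=\tfrac14|\xi|^2q_\zeta+\tfrac k8\big(|\zeta|^2|\xi|^4+q_\zeta^2\big)+\tfrac{3\varepsilon}2\big(q_\zeta+k|\zeta|^2|\xi|^2\big).\tag{3.1}$$
In particular, $W_\zeta$ depends smoothly on $\zeta\in\mathbb R^2$, and $W_0=0$.

If $\varepsilon>0$ and $\zeta\ne0$, then $DW_\zeta$ is an analytic diffeomorphism of the plane. Its inverse is the gradient of a function $w$ with separated variables in the frame $(e,e^\perp)$. In that frame,
$$(w_1^2+\varepsilon)w_{11}=\frac1{3a_+},\qquad(w_2^2+\varepsilon)w_{22}=\frac1{3a_-},\qquad w_{12}=0.$$
So $w$ solves (2.1).

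Set $F_\zeta(\xi,\xi')=DW_\zeta(\xi)-DW_\zeta(\xi')$, written $F^{c,\varepsilon}_\zeta$ when the parameters matter. A *coincidence* for a $C^1$ function $h$, based at $x_0$, is a pair $(x,\zeta)$ with $x\ne x_0$ and
$$x-x_0=F_\zeta(Dh(x),Dh(x_0)).$$
This says that a translate of $w$ has the same gradient as $h$ at both $x_0$ and $x$.

**Lemma 3.1.** *Let $\varepsilon>0$, and let $h$ be an analytic solution of (2.1) near a closed ellipse $\overline D$. Fix a base point $x_0\in D$. If $(x,\zeta)$ is a coincidence with $x\in\overline D$, then there is a coincidence $(x',t\zeta)$ with $x'\in\partial D$ and $0<t\le1$.*

*Proof.* Suppose not. Then $x\in D$, and the maps
$$G_t(z)=z-x_0-F_{t\zeta}(Dh(z),Dh(x_0)),\qquad0\le t\le1,$$
do not vanish on $\partial D$. Therefore $\deg(G_1,D,0)=\deg(G_0,D,0)=1$.

Translate the solution $w$ associated with $\zeta$ so that $Dw(x_0)=Dh(x_0)$. Then
$$G_1=DW_\zeta(Dw)-DW_\zeta(Dh)=B\,(Dw-Dh),$$
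where $B(z)$ is an average of $D^2W_\zeta$. This matrix is diagonal in the frame $(e,e^\perp)$ and has negative determinant. Hence $Dw-Dh$ has degree $-1$ in $D$.

This field does not vanish on $\partial D$, so by analyticity $w-h$ is nowhere locally constant. By (T5), each zero of the field has index at most $-1$. It therefore has only one zero. But it vanishes at both $x_0$ and $x$. ∎

This already gives the homogeneous estimate. If $c=0$, the map $\zeta\mapsto F_\zeta(\xi,\xi')$ is linear. Since $|t^3-t'^3|\ge|t-t'|^3/4$, we have
$$|F_\zeta(\xi,\xi')|\ge\tfrac18|\zeta||\xi-\xi'|^3.$$
So any two points with different gradients determine a coincidence. With $L=\max_{\overline D}|Dh|$, Lemma 3.1 gives $\operatorname{dist}(x_0,\partial D)\le2|\zeta|(L^3+3\varepsilon L)$. Consequently
$$|Dh(x)-Dh(x_0)|^3\le16(L^3+3\varepsilon L)\frac{|x-x_0|}{\operatorname{dist}(x_0,\partial D)}.$$
The next two sections extend this argument to variable $f$.

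## 4. Estimates uniform under anisotropic scaling

For $0<s\le1$, let $S=\operatorname{diag}(1,s)$ and $m_s=(1-s)/s$. Associate with a function $v(y)$ the function
$$U(x)=v(Sx)+m_sx_2.$$
Then $\Delta_\infty U(x)=\mathcal A_sv(Sx)$, where
$$\mathcal A_sv=\langle D^2v\,a,a\rangle,\qquad a=(v_1,\,1-s+s^2v_2).$$
We transfer Section 3 to $v$ by the substitutions
$$y=Sx,\qquad\xi=m_se_2+S\eta,\qquad\xi'=m_se_2+S\eta',\qquad\zeta=S\omega.$$
Thus $(y,\omega)$ is a coincidence for $v$, based at $y_0\ne y$, when
$$y-y_0=\Phi^\varepsilon(\omega;Dv(y),Dv(y_0)),\qquad\text{where }\ \Phi^\varepsilon(\omega;\eta,\eta')=SF^{c,\varepsilon}_{S\omega}(\xi,\xi').$$
Let $M$ be the matrix of the linear map $\zeta\mapsto F^{0,0}_\zeta(\xi,\xi')$, and put $M_s(\eta,\eta')=SMS$.

**All constants in this section are independent of $s$.**

**Lemma 4.1.** *Let $L\ge1$, $|\eta|,|\eta'|\le L$, $|\omega|\le1$ and $|c|\le1$. Write $\Phi^0=M_s\omega+R$. With $C=C(L)$, the following hold.*

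*(i) We have $\|M_s\|+|D_{(\eta,\eta')}\Phi^0|\le C$, and*
$$|R|\le C|c||\omega|^2,\qquad|D_\omega R|\le C|c|,\qquad|\Phi^\varepsilon-\Phi^0|\le C\varepsilon.$$
*In particular, $|\Phi^0|\le C\min\{|\omega|,|\eta-\eta'|\}$.*

*(ii) If $\eta\ne\eta'$, then $\|M_s^{-1}\|\le C|\eta-\eta'|^{-6}$.*

*(iii) There is an absolute constant $L_0\ge1$ such that $\|M_s(\eta,0)^{-1}\|\le1/4$ whenever $|\eta|\ge L_0$.*

*Proof.* (i) We have
$$|\xi|^2q_\zeta=\zeta_1(\xi_1^4-\xi_2^4)+2\zeta_2(\xi_1^3\xi_2+\xi_1\xi_2^3),$$
$$|\zeta|^2|\xi|^4+q_\zeta^2=(2\zeta_1^2+\zeta_2^2)(\xi_1^4+\xi_2^4)+4\zeta_1\zeta_2(\xi_1^3\xi_2-\xi_1\xi_2^3)+6\zeta_2^2\xi_1^2\xi_2^2.$$
For $\zeta=S\omega$, both are combinations of
$$\xi_1^4,\qquad s\xi_1^3\xi_2,\qquad s^2\xi_1^2\xi_2^2,\qquad s\xi_1\xi_2^3,\qquad\xi_2^4,$$
with coefficients respectively linear and quadratic in $\omega$. These five functions have bounded Hessians in $\eta$, because $|\xi_1|\le L$, $|\xi_2|\le C/s$ and $\partial_{\eta_2}=s\partial_{\xi_2}$. Also $|k|+|D_\omega k|\le C|c|$. Since $\Phi^\varepsilon$ is the increment of the $\eta$-gradient of $W_{S\omega}$, assertion (i) follows from (3.1).

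(ii) Put $\bar\xi=(\xi+\xi')/2$ and $d=(\xi-\xi')/2$. The columns of $M$ are the increments, from $\xi'$ to $\xi$, of
$$(\xi_1^3,-\xi_2^3)\qquad\text{and}\qquad\tfrac12(3\xi_1^2\xi_2+\xi_2^3,\ \xi_1^3+3\xi_1\xi_2^2).\tag{4.1}$$
A common rotation of $\xi,\xi'$ multiplies $M$ on each side by a rotation. So we may compute its determinant with $d_2=0$, which gives
$$\det M=2\big(3(\bar\xi\cdot d)^2+|d|^4\big)\big(3|\bar\xi|^2+|d|^2\big).$$
Define $\rho,T\ge0$ by $\rho^4=(\bar\xi\cdot d)^2+|d|^4$ and $T^2=|\bar\xi|^2+|d|^2$. Then $|d|\le\rho\le T$, and
$$\det M_s\ge2\rho^4(sT)^2.\tag{4.2}$$

If $s\ge1/(4L)$, then $|d|\ge|\eta-\eta'|/(8L)$.

If $s<1/(4L)$, then $sT\ge s\bar\xi_2\ge1/2$. In this case $|\eta_1-\eta_1'|\le2\rho$, and
$$2\bar\xi\cdot d=\bar\xi_1(\eta_1-\eta_1')+s\bar\xi_2(\eta_2-\eta_2').$$
Hence $|\eta-\eta'|\le\min\{2L,C(\rho+\rho^2)\}\le C\rho$.

In both cases $\det M_s\ge|\eta-\eta'|^6/C$. Together with $\|M_s\|\le C$, this proves (ii).

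(iii) Now $\xi'=(0,m_s)$, and all constants are absolute. We have
$$|\xi_1|\le2\rho,\qquad|\xi_2^2-m_s^2|=|4\bar\xi\cdot d-\xi_1^2|\le8\rho^2.$$
Since $T\le C(|\xi_2+m_s|+|d|)$, it follows that $T|\xi_2-m_s|\le C\rho^2$. Thus (4.1) gives
$$|M_{11}|\le C\rho^3,\qquad|M_{12}|+|M_{21}|\le C\rho^2T,\qquad|M_{22}|\le C\rho T^2.$$
By (4.2),
$$\|M_s^{-1}\|\le C\big(\rho^{-3}+\rho^{-2}(sT)^{-1}+\rho^{-1}(sT)^{-2}\big).$$

If $s\le1/2$, then $sT\ge sm_s/\sqrt2\ge1/3$, so $|\eta_2|=|\xi_2-m_s|/s\le C\rho^2$. If $s\ge1/2$, then $sT\ge\rho/2$ and $|\eta_2|\le4\rho$. Therefore, as $|\eta|\to\infty$, we have $\rho\to\infty$ and eventually $sT\ge1/3$, uniformly in $s$. This proves (iii). ∎

**Proposition 4.2.** *There are absolute constants $\delta_0,\gamma\in(0,1)$ with the following property. Let $v$ be $L$-Lipschitz on $\overline B_4$, with $L\ge1$, and suppose*
$$|\mathcal A_sv-c|\le\delta\text{ in }B_4,\qquad|c|\le\delta_0,\qquad0<\delta\le\delta_0.$$
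*Then $v\in C^1(B_2)$. For a sequence $\varepsilon\to0$, there are analytic solutions $h^\varepsilon$ in $B_4$ of*
$$\mathcal A_sh+\varepsilon(h_{11}+s^2h_{22})=c\tag{4.3}$$
*such that $|Dv-Dh^\varepsilon|\le C(L)\delta^\gamma$ on $\overline B_1$.*

*Proof.* Assume $v(0)=0$ and $\delta_0\le10^{-3}$. Equation (4.3) is (2.1) in the variables $y$. Solve it by (T4), with smooth $L$-Lipschitz boundary data converging to $v$. Let $h$ be the uniform limit of a sequence of these solutions $h^\varepsilon$.

*Step 1: $|v-h|\le C\delta^{1/10}$.* If $s\ge1/(4L)$, apply Lemma 2.1 to $U$.

If $s<1/(4L)$, then $|s^2U|\le5$, and every test function for $U$ has gradient of length at least $1/(2s)$. Let $\vartheta=50\delta$ and $\phi_\pm(t)=t\pm\vartheta s^4t^2$. Then $|\phi_\pm'(U)-1|\le\vartheta$, and (2.2) gives
$$\Delta_\infty\phi_+(U)\ge c-\delta-4\vartheta(|c|+\delta)+\vartheta/10\ge c+\delta.$$
Similarly $\Delta_\infty\phi_-(U)\le c-\delta$. Since $|\phi_\pm(U)-U|\le25\vartheta$, (T1) gives $|v-h|\le C\delta$.

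*Step 2: $|Dh^\varepsilon|\le C$ on $\overline B_3$ for small $\varepsilon$.* We adapt Radó's argument for saddle surfaces. Fix $y_0\in\overline B_3$, and put $\eta=Dh^\varepsilon(y_0)$ and $t_0=m_s+s\eta_2$.

Let $\ell(y)=\eta_1y_1+g(y_2)$ be the solution of (4.3) with the same value and gradient as $h^\varepsilon$ at $y_0$. Explicitly, $t=m_s+sg'(y_2)$ is determined by
$$\Psi'(t)-\Psi'(t_0)=3c\,(y_2-y_{0,2})/s.$$
The left side has absolute value at least $\max\{\frac14|t-t_0|^3,\frac34t_0^2|t-t_0|\}$. Hence, on $\overline B_4$,
$$|D\ell-\eta|\le\min\big\{(84|c|)^{1/3}s^{-4/3},\ 28|c|(st_0)^{-2}\big\}.$$
Since $st_0=1-s+s^2\eta_2$, either $|st_0|\ge1/4$ or $s^{-2}\le4(1+|\eta|)$. In both cases $|D\ell-\eta|\le C_0|c|^{1/3}(1+|\eta|)$, with $C_0$ absolute.

Suppose $|\eta|\ge1$. In $C^1(\partial B_4)$, the function $(\ell-h^\varepsilon)/|\eta|$ then differs from $(y-y_0)\cdot\eta/|\eta|$ by at most $C_0'\delta_0^{1/3}+C(L)/|\eta|$, with $C_0'$ absolute. Here we used Step 1 to bound $h^\varepsilon(y_0)$. Since $|y_0|\le3$, this affine function has exactly two zeros on the circle, and they are uniformly simple. So if $\delta_0$ is a small absolute constant and $|\eta|$ is large in terms of $L$, then $\ell-h^\varepsilon$ also has exactly two zeros on $\partial B_4$, both simple.

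By (T5), however, $\ell-h^\varepsilon$ has at least four alternating sectors at $y_0$. By the maximum principle, each positive sector is joined within $\{\ell>h^\varepsilon\}$ to the single positive boundary arc. We obtain a Jordan curve through $y_0$ on which $\ell\ge h^\varepsilon$ and which encloses a negative sector. This contradicts the maximum principle. Hence $|\eta|\le C(L)$.

*Step 3: a Hölder bound for $Dh$.* Let $y,y_0\in\overline B_2$, and suppose $\tau=|Dh^\varepsilon(y)-Dh^\varepsilon(y_0)|>0$. Apply Lemma 4.1 with the gradient bound of Step 2. Put $r=\sigma\tau^6$, with $\sigma=\sigma(L)$ small. On the circle $|\omega|=r$,
$$|M_s\omega|-|R|\ge\tau^6r/C-Cr^2\ge\tau^6r/(2C).$$

If $|y-y_0|+C\varepsilon<\tau^6r/(2C)$, degree theory gives a coincidence $(y,\omega)$ based at $y_0$ with $|\omega|\le r$. Lemma 3.1 then gives one at a point $y'\in\partial B_3$, and so
$$1\le|y'-y_0|\le Cr+C\varepsilon.$$
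This is impossible for small $\sigma$ and $\varepsilon$. We conclude that
$$|Dh^\varepsilon(y)-Dh^\varepsilon(y_0)|^{12}\le C(|y-y_0|+\varepsilon).$$
By Arzelà–Ascoli, $h^\varepsilon\to h$ in $C^1(\overline B_2)$, and $[Dh]_{1/12,B_2}\le C$.

*Step 4: conclusion.* For $y\in B_3$ and $r\le\delta_0$, the function $v_{y,r}$ is $L$-Lipschitz on $\overline B_4$ and satisfies $|\mathcal A_sv_{y,r}|\le r$. Apply Steps 1–3 to it, with $c=0$ and $\delta=r$. Lemma 2.2 gives $[Dv]_{\beta,B_2}\le C(L)$ for an absolute $\beta\in(0,1/12)$.

Interpolating this with Steps 1 and 3 gives $|Dv-Dh|\le C\delta^\gamma$ on $\overline B_1$, where $\gamma=\beta/(10+10\beta)$. Since $Dh^\varepsilon\to Dh$ uniformly, the proposition follows. ∎

We can now transfer Lemma 3.1 to $v$. Coincidences for $v$ will always have base point $0$ and $\varepsilon=0$.

**Proposition 4.3.** *Given $L\ge1$ and $\kappa>0$, there are $C_*\ge1$ and $\delta_1\in(0,\delta_0]$, with $C_*\delta_1^\gamma\le1/2$, such that the following holds. Let $v$ be as in Proposition 4.2, with $|c|,\delta\le\delta_1$. Suppose $v$ has a coincidence $(y,\omega)$ with*
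$$|y|\le1,\qquad|\omega|\le1-C_*\delta^\gamma,\qquad|Dv(y)-Dv(0)|\ge\kappa.$$
*Then $v$ has a coincidence $(y',\omega')$ with $|y'|=1$ and $|\omega'|\le1$.*

*Proof.* We first show that coincidences are stable. Suppose $y=\Phi^{\varepsilon_1}(\omega;\eta,\eta')$ with $|\eta-\eta'|\ge\kappa'>0$. Let $\tilde\eta,\tilde\eta'$ be within $\sigma$ of $\eta,\eta'$, with all four vectors in $\overline B_{L+1}$, and let $\varepsilon_1,\varepsilon_2\in[0,\sigma]$. For $|\omega|,|\tilde\omega|\le1$, Lemma 4.1(i) gives
$$\Phi^{\varepsilon_2}(\tilde\omega;\tilde\eta,\tilde\eta')-y=M_s(\eta,\eta')(\tilde\omega-\omega)+E(\tilde\omega),\qquad|E|\le C\big(|c||\tilde\omega-\omega|+\sigma\big).$$
By Lemma 4.1(ii), there is $C_2=C_2(L,\kappa')$ such that $\tilde\omega\mapsto\omega-M_s^{-1}E(\tilde\omega)$ maps $\overline B_{C_2\sigma}(\omega)$ into itself, provided $|c|$ is small and $|\omega|\le1-C_2\sigma$. Brouwer's theorem gives $\tilde\omega$ in this disc with $y=\Phi^{\varepsilon_2}(\tilde\omega;\tilde\eta,\tilde\eta')$.

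Now let $\sigma=C(L)\delta^\gamma$ be the error in Proposition 4.2, and take $h^\varepsilon$ with $\varepsilon\le\sigma$. Stability gives a coincidence $(y,\tilde\omega)$ for $h^\varepsilon$, with $|\tilde\omega|\le|\omega|+C\sigma$. Lemma 3.1 gives a coincidence $(y',t\tilde\omega)$ for $h^\varepsilon$, with $|y'|=1$ and $t\le1$. By Lemma 4.1(i),
$$1\le C|Dh^\varepsilon(y')-Dh^\varepsilon(0)|+C\varepsilon.$$
So these two gradients are separated by a constant depending only on $L$. A second application of stability gives a coincidence $(y',\omega')$ for $v$ with $|\omega'|\le|\omega|+C\sigma$. Choosing $C_*$ large and then $\delta_1$ small justifies both applications and gives $|\omega'|\le1$. ∎

## 5. Proof of Theorem 1

By (T2) and Proposition 4.2 with $s=1$, applied to the functions $u_{y,r}$, we have $u\in C^1(B_1)$ and $|Du|\le C_1$ in $B_{3/4}$.

Fix a point of $B_{1/2}$ and make it the origin. Subtract a constant and rotate so that $u(0)=0$ and $Du(0)=me_2$ with $m\ge0$. We use the following data:

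- in case (a), $c=0$ and $\mu_j=1$;
- in case (b), $c=f(0)$ and $\mu_j=4^{-j\theta}$.

Put $L=4L_0$. By Lemma 4.1(i), there is an absolute $\kappa\in(0,1]$ such that
$$|\eta|\le L,\quad|\omega|\le1,\quad|\Phi^0(\omega;\eta,0)|\ge\tfrac1{16}\quad\Longrightarrow\quad|\eta|\ge\kappa.\tag{5.1}$$
Take $C_*,\delta_1$ from Proposition 4.3. Let $\lambda_0=8C_1/\kappa$, and let $K_0\ge\max\{1/\delta_1,40\lambda_0^3\}$ be a large absolute constant. Define
$$\lambda_j=2^{-j}\lambda_0,\qquad t_j=C_*(\mu_j/K_j)^\gamma,\qquad K_{j+1}=(1+2t_j)K_j.\tag{5.2}$$
Note that $t_j\le1/2$.

**The rescaled functions.** Put $s_j=\lambda_j/(\lambda_j+m)$ and $S_j=\operatorname{diag}(1,s_j)$, and define
$$y^{(j)}=\frac{K_j}{\lambda_j^3}S_jx,\qquad v_j(y^{(j)})=\frac{K_j}{\lambda_j^4}\big(u(x)-mx_2\big),\qquad E_j=\{x:|y^{(j)}|\le4\}.$$
The function $U$ associated with $v_j$ is $K_j\lambda_j^{-4}u(\lambda_j^3\,\cdot/K_j)$. Therefore
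$$\mathcal A_{s_j}v_j=K_j^{-1}\Delta_\infty u,\qquad Du(x)-Du(0)=\lambda_jS_jDv_j(y^{(j)}).$$

The map $F^{c,0}_\zeta$ is homogeneous of degree three, and $KF^{c,0}_\zeta=F^{c/K,0}_{K\zeta}$. So $(x,\zeta)$ is a coincidence for $u$ with constant $c$ exactly when $(y^{(j)},\omega^{(j)})$ is a coincidence for $v_j$ with constant $c/K_j$, where $\omega^{(j)}=K_jS_j^{-1}\zeta$.

Since $1/2\le s_{j+1}/s_j\le1$ and $(1+2t_j)^{-1}\le1-t_j$, corresponding quantities satisfy
$$4|y^{(j)}|\le|y^{(j+1)}|\le16|y^{(j)}|,\qquad|Dv_{j+1}|\le4|Dv_j|,\qquad|\omega^{(j)}|\le(1-t_j)|\omega^{(j+1)}|.\tag{5.3}$$
As $s_0\ge1/2$, we have $E_0\subset B_{1/4}$, and then $E_j\subset B_{4^{-j-1}}$. In both cases (a) and (b), it follows that
$$|\mathcal A_{s_j}v_j-c/K_j|\le\mu_j/K_j\quad\text{in }B_4.$$

**Claim.** *For every $j\ge0$:*

1. *$|Dv_j|\le L$ on $\overline B_4$;*
2. *$v_j$ has no coincidence with $|y|=1$ and $|\omega|\le1$.*

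For $j=0$, both statements follow from $|Dv_0|\le4C_1/\lambda_0<\kappa$ and (5.1).

Assume them for $j$. By Proposition 4.3, $v_j$ has no coincidence with
$$|y|\le1,\qquad|\omega|\le1-t_j,\qquad|Dv_j(y)|\ge\kappa.\tag{5.4}$$

Suppose $|Dv_j(y)|\ge L_0$ at some point with $|y|\le1$. By Lemma 4.1, at the gradients $(Dv_j(y),0)$ we have $\|M_{s_j}^{-1}\|\le1/4$ and $|R|\le C/K_0\le1$. The map
$$\omega\mapsto M_{s_j}^{-1}(y-R(\omega))$$
therefore sends $\overline B_{1/2}$ into itself. A fixed point gives a coincidence satisfying (5.4), which is impossible. Hence $|Dv_j|<L_0$ on $\overline B_1$. By (5.3), statement 1 holds for $j+1$.

Next, suppose $v_{j+1}$ has a coincidence with $|y|=1$ and $|\omega|\le1$. By (5.3), it corresponds to a coincidence for $v_j$ with $1/16\le|y|\le1/4$ and $|\omega|\le1-t_j$. By (5.1), this satisfies (5.4), which is again impossible. The claim is proved.

**Conclusion.** Let $r_j=\lambda_j^3/K_j$, so that $r_j\le8^{-j}$ and $\overline B_{r_j}\subset E_j$. For $r_{j+1}<|x|\le r_j$, statement 1 gives
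$$|Du(x)-Du(0)|^3\le L^3\lambda_j^3\le8L^3K_{j+1}|x|.\tag{5.5}$$
For $|x|>r_0$, the bound $|Du|\le C_1$ suffices.

In case (a), (5.2) gives $K_{j+1}^\gamma\le K_j^\gamma+2\gamma C_*$. Hence, in (5.5),
$$K_{j+1}\le C(1+j)^{1/\gamma}\le C\big(\log(2/|x|)\big)^{1/\gamma}.$$
This proves (a) with $N=1/(3\gamma)$.

In case (b), $\sum_jt_j\le C_*\sum_j4^{-j\theta\gamma}<\infty$. Hence $K_j\le C(\theta)$, and (5.5) proves (b). ∎

## 6. Proof of Theorem 2

Adding dummy variables preserves viscosity solutions, so take $n=2$. Put $r=|x|$, $\Lambda=\log(4/r)$ and $w=|x_1|^{4/3}-|x_2|^{4/3}$. Then $u=\Lambda^bw$, with $u(0)=0$.

Off the axes,
$$w_1^2w_{11}=\tfrac{64}{81}=-w_2^2w_{22},\qquad w_{12}=0.$$
Direct differentiation gives
$$u_i=\Lambda^bw_i(1+P_i),\qquad u_{ij}=\Lambda^b(w_{ij}+Q_{ij}),\qquad\text{where }\ P_i=-\frac{b\,w\,x_i}{\Lambda r^2w_i}.$$
Here $x_i/w_i=\pm\frac34|x_i|^{2/3}$, and $Q_{ij}$ involves only $w$, $Dw$ and derivatives of $\Lambda^b$. So $P_i$ and $Q_{ij}$ extend continuously to $B_1\setminus\{0\}$, with
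$$|P_i|\le C/\Lambda,\qquad|Q_{ij}|\le Cr^{-2/3}/\Lambda.$$
Off the axes we therefore have $\Delta_\infty u=f$, where
$$f=\Lambda^{3b}\Big[\tfrac{64}{81}\big((1+P_1)^2-(1+P_2)^2\big)+\sum_{i,j}w_iw_j(1+P_i)(1+P_j)Q_{ij}\Big].$$
This function is continuous on $B_1\setminus\{0\}$, and $|f|\le C\Lambda^{3b-1}$. Set $f(0)=0$. Then $f$ is bounded, and it is continuous if $b<1/3$.

It remains to check the viscosity conditions on the axes. Consider a point $(0,x_2)$ with $x_2\ne0$. As $x_1\to0$,
$$u(x_1,x_2)-u(0,x_2)\sim\Lambda^b|x_1|^{4/3},$$
so no $C^2$ function touches $u$ from above there. If $\phi$ touches from below, then $D\phi=(0,u_2)$ and $\phi_{22}\le u_{22}$. Thus
$$\Delta_\infty\phi\le u_2^2u_{22}=f-\tfrac{64}{81}\Lambda^{3b}\le f.$$
The other axis is symmetric, with the signs reversed. At the origin, no $C^2$ function touches $u$ from either side. So $u$ is a viscosity solution.

Finally, $Du(0)=0$ and $u(t,0)=t^{4/3}(\log(4/t))^b$ for $t>0$. Hence $u$ is not $C^{1,1/3}$ near $0$. Taking $b=1/3$ shows that $N\ge1/3$ in Theorem 1(a). ∎

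## 7. Proof of Theorem 4

Let $\nu=1/\alpha(p)\in[1,3)$. It is the positive root of $\nu(\nu+1)=(p-1)(3-\nu)$. We replace (3.1) by
$$W_\zeta(\xi)=|\xi|^{\nu-1}q_\zeta(\xi).$$
These are Legendre transforms of Aronsson's quasiradial $p$-harmonic functions [A2]. All constants below are absolute.

**The models.** Let $V=DW_{(1,0)}$ and $\kappa=(\nu-1)/(\nu+3)\in[0,1/3)$. In complex notation,
$$V(re^{i\varphi})=\tfrac{\nu+3}2\,r^\nu e^{-i\varphi}(1+\kappa e^{4i\varphi}).$$
In particular $|\xi|^\nu\le|V(\xi)|\le4|\xi|^\nu$, and
$$-\partial_\varphi\arg V=\frac{(1-3\kappa)(1+\kappa)+4\kappa\sin^22\varphi}{|1+\kappa e^{4i\varphi}|^2}\ge\frac{3-\nu+\sin^22\varphi}C.\tag{7.1}$$
So $V$ is a homeomorphism of the plane of degree $-1$, and an analytic diffeomorphism away from $0$.

For $\zeta\ne0$, the function $W_\zeta$ is $|\zeta|$ times a rotation of $W_{(1,0)}$. It satisfies
$$W_{rr}+(p-1)\big(W_r/r+W_{\varphi\varphi}/r^2\big)=0,$$
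which is the Legendre transform of the $p$-Laplace equation. Thus $(DW_\zeta)^{-1}$ is the gradient of a function that is analytic and $p$-harmonic away from $0$.

We claim that
$$|V(\xi)-V(\xi')|\ge|\xi-\xi'|^\nu/C.\tag{7.2}$$
By homogeneity and continuity, assume $|\xi|=1\ge|\xi'|=r>0$. Let $t\in[0,\pi]$ be the angle between $\xi$ and $\xi'$, and put $\sigma=3-\nu$. Since $V$ is odd, (7.1) shows that the angle between their images is at least $(\sigma t+t^3)/C$. Moreover, $\sigma t+t^3\ge t^\nu/C$:

- this is clear if $\sigma\ge1$;
- if $t\le\sigma<1$, then $\sigma t\ge t^2\ge t^\nu$;
- if $t\ge\sigma$, then $t^3\ge\sigma^\sigma t^\nu\ge e^{-1/e}t^\nu$.

Hence $D=|V(\xi)-V(\xi')|$ satisfies $D\ge t^\nu/C$. Comparing lengths also gives $D\ge1-r-Ct$. Since $D\le8$, we obtain $|\xi-\xi'|\le1-r+t\le CD^{1/\nu}$. This is (7.2).

**The degree argument.** Let $u$ be nonconstant and $p$-harmonic, normalized by $\max_{\overline B_{3/4}}|Du|=1$. Such a function is $C^1$, has isolated critical points [M], and is analytic away from them. By continuity, it suffices to consider $x,x_0\in B_{1/2}$ at which the gradients are nonzero and distinct.

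By linearity in $\zeta$ and (7.2), there is $\zeta\ne0$ with
$$x-x_0=DW_\zeta(Du(x))-DW_\zeta(Du(x_0)),\qquad|\zeta|\le\frac{C|x-x_0|}{|Du(x)-Du(x_0)|^\nu}.$$
The theorem follows once we show $|\zeta|\ge1/40$.

Suppose $|\zeta|<1/40$. Put $z=x_0-DW_\zeta(Du(x_0))$, and define $w$ by $Dw(y)=(DW_\zeta)^{-1}(y-z)$. Then $|z|<3/5$. On $\partial B_{3/4}$,
$$|Dw(y)|^\nu\ge\frac{|y-z|}{4|\zeta|}>1.$$
So $Dw-Du$ has degree $-1$ in $B_{3/4}$.

The function $w-u$ is analytic off a discrete set and is not constant. Hence it is nowhere locally constant. By (T5), $Dw-Du$ has degree at most $-1$ on each of two small discs centred at $x$ and $x_0$.

Move $z$ slightly so that $Du(z)\ne0$. This leaves all three degrees unchanged. Every zero of $Dw-Du$ now occurs where both gradients are nonzero, so by (T5) it is isolated and has negative index. The total degree is therefore at most $-2$, a contradiction. ∎
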